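\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumitem,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{observation}[theorem]{Observation}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Cl}{\operatorname{Cl}}

\title{A sharp bound for the fractional R\"odl theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every graph with fractional chromatic number $k$ contains a triangle-free subgraph with fractional chromatic number
\[ \Omega\bigg( \sqrt{\frac{k}{\log k}}\, \bigg). \]
Complete graphs show that this is best possible up to the implied constant. This determines the order of the threshold in the fractional form of R\"odl's theorem, due to Mohar and Wu, and extends Kim's lower bound for $R(3,k)$ from complete graphs to arbitrary weighted host graphs.
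\end{abstract}

\maketitle

\section{Introduction}

A \emph{weighting} of a graph $G$ is a function $w:V(G)\to[0,1]$ of total weight one. If $\alpha_w(G)$ denotes the largest weight of an independent set, then the \emph{fractional chromatic number} $\chi_f(G)$ is the maximum of $1/\alpha_w(G)$ over all weightings. In 1977, R\"odl~\cite{Rodl} proved that every graph of sufficiently large chromatic number has a triangle-free subgraph of chromatic number at least $t$. The corresponding statement for $\chi_f$ was proved some forty years later by Mohar and Wu~\cite{MW}. We may therefore define $\varphi(t)$ to be the infimum of those $k$ for which every graph $G$ with $\chi_f(G)\ge k$ has a triangle-free subgraph $H$ with $\chi_f(H)\ge t$.

Taking $G$ to be complete shows that $\varphi(t)=\Omega(t^2\log t)$, whereas the proof of Mohar and Wu gives an upper bound of tower type. In this paper we show that complete graphs are the worst hosts, up to a constant factor.

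\begin{theorem}\label{thm:main}
There exists $c>0$ such that every graph $G$ with $\chi_f(G)=k\ge2$ contains a triangle-free subgraph $H$ with
\[ \chi_f(H)\ge c\sqrt{\frac{k}{\log k}}\, . \]
Moreover, $\varphi(t)=\Theta(t^2\log t)$.
\end{theorem}

The proof works with any prescribed weighting. For the uniform weighting it gives the following.

\begin{theorem}\label{thm:alpha}
There exists $C>0$ such that every graph with $n$ vertices and independence number $\alpha\le n/2$ has a spanning triangle-free subgraph with independence number at most
\[ C\sqrt{n\alpha\log(n/\alpha)}\, . \]
\end{theorem}

The case $\alpha=1$ is Kim's theorem~\cite{Kim} that $R(3,t)=\Omega(t^2/\log t)$, and disjoint unions of cliques show that the bound has the correct order for every $\alpha$. Applying Theorem~\ref{thm:alpha} to an induced subgraph, we see that Theorem~\ref{thm:main} also holds with $\chi_f$ replaced by the Hall ratio $\max_U |U|/\alpha(G[U])$.

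The construction rests on an idea of Campos, Jenssen, Michelen and Sahasrabudhe~\cite{CJMS}. A blow-up of a small random graph supplies many edges while closing few pairs, and the structured independent sets that it creates can be destroyed by a second, independent source of edges. We use this idea in the form given to it by Hefty, Horn, King and Pfender~\cite{HHKP}, where the second source is another blow-up. This produces a triangle-free \emph{template} $T$ whose size depends only on $k$. We label the vertices of $G$ by random vertices of $T$, and keep the edges of $G$ whose labels are adjacent.

What is new here is the analysis. We know nothing about the degrees or codegrees of $G$, its order is not bounded in terms of $k$, and its weights may lie on many different scales. A union bound over independent sets using the edges of $T$ is therefore not available. Instead, we measure how much information a heaviest independent set reveals about each label. We show that the labels of most of its vertices must be much more predictable than the entropy of the set allows.

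\subsection{A history of the problem}

Erd\H{o}s~\cite{E59} proved in 1959 that there are graphs of arbitrarily large girth and chromatic number. In the 1960s, Erd\H{o}s and Hajnal (see~\cite{E69}) asked whether such graphs can be found as subgraphs of every graph of sufficiently large chromatic number. R\"odl's theorem answers this for girth four. For girth five the answer was recently shown to be negative; see Nguyen and Walczak~\cite{NW}. Thus the triangle-free case is the only non-trivial one in which the answer is positive for all hosts. Li~\cite{Li} obtained a positive answer for every girth when the number of edges of the host is polynomial in its chromatic number.

R\"odl's proof gives a tower of height $\Theta(t^2\log t)$. Mohar and Wu~\cite{MW} follow the same induction, passing repeatedly to a neighbourhood, and so also obtain a tower. Steiner~\cite{Steiner} recently connected the problem to multicolour Ramsey numbers. He reduced R\"odl's bound to a single exponential, and proved versions for large odd girth and for other parameters, including $\chi_f$ and the Hall ratio. We know of no polynomial upper bound for $\varphi$ in the literature.

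When the host is complete, the problem is essentially that of estimating $R(3,t)$. Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} (see also Shearer~\cite{Shearer}) proved that every triangle-free graph $H$ on $n$ vertices satisfies
\begin{equation}\label{eq:AKS}
\alpha(H)=\Omega\big(\sqrt{n\log n}\big),
\end{equation}
and Kim~\cite{Kim} showed that this is sharp. Blow-ups were introduced to the problem in~\cite{CJMS,HHKP} to improve the leading constant, and they also give a short proof of Kim's theorem~\cite{HHHKP}.

The work closest to ours technically is that of Andrades, Campos and Morris~\cite{ACM}, who determined the order of $R(3,3,t)$ by counting independent sets in the construction of~\cite{HHKP}. We take from them the size of the blown-up graphs, and the principle that a set either has many open pairs or is explained by a few neighbourhoods. From Mohar and Wu we take the idea of ordering the vertices by weight and comparing initial segments. Our setting is also related to Zhu's theorem~\cite{Zhu} that $\chi_f(G\times T)=\min\{\chi_f(G),\chi_f(T)\}$. There each vertex of $G$ receives every label, whereas here it receives only one.

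\subsection{The ordinary chromatic number}

Lov\'asz~\cite{Lovasz} proved that every graph $G$ on $n$ vertices satisfies $\chi(G)\le(1+\log n)\chi_f(G)$. Theorem~\ref{thm:main} therefore has the following immediate consequence.

\begin{corollary}
There exists $C>0$ such that, for all $n,t\ge2$, every graph on $n$ vertices with chromatic number at least $Ct^2\log t\cdot\log n$ has a triangle-free subgraph with chromatic number at least $t$.
\end{corollary}

Our method does not remove the factor $\log n$, since it controls most of the weight of an independent set rather than all of it. We tentatively suggest that the factor is unnecessary.

\begin{conj}
There exists $C>0$ such that, for all $t\ge 2$, every graph with chromatic number at least $Ct^2\log t$ has a triangle-free subgraph with chromatic number at least $t$.
\end{conj}

\section{Heuristic discussion of the construction}\label{sec:heuristic}

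This section is motivation only, and nothing in it is used in the proofs. Suppose that $\alpha_w(G)\le1/k$, that $T$ is a triangle-free graph of density about $p$, and that $H\subset G$ is obtained from a random labelling by the vertices of $T$.

\subsection{Where the bound comes from}

Order the vertices of $G$ and consider a set $I$ of weight $\rho$. The vertices of $I$ with fewer than $d$ earlier neighbours in $I$ induce a $d$-colourable subgraph of $G$, so they have weight at most $d/k$. Any other vertex should avoid all of its earlier neighbours in $H$ with probability at most about $e^{-pd}$. Specifying $I$ costs entropy roughly $\log(1/\rho)$ per vertex, so we should take $d$ of order $p^{-1}\log(1/\rho)$. On the other hand, the vertices whose labels lie in a given neighbourhood of $T$ form an independent set of weight about $p$. The best we can hope for is thus
\begin{equation}\label{eq:heuristic}
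\alpha_w(H)\approx p+\frac{\log(1/p)}{pk},
\end{equation}
which is smallest when $p$ has order $\sqrt{(\log k)/k}$.

There is a difficulty with this calculation. The vertices with fewer than $d$ earlier neighbours may form a constant proportion of $I$, and they can be chosen almost freely. Their entropy can be spent on steering the other labels into sparse parts of $T$. If those parts have density about $p$, then each steered vertex only just pays for itself, and nothing is left to pay for the free vertices. The same difficulty is behind the logarithmic loss in the method of Alon and R\"odl~\cite{AR}.

\subsection{Why blow-ups help}

Let the labels be pairs in $[m]^2$, where $m$ is a small multiple of $p^{-2}$, and blow up an independent copy of $G(m,p)$ along each coordinate. As in~\cite{CJMS}, only a small proportion of pairs have a common neighbour within either blow-up. We call these pairs closed. Removing the edges on closed pairs destroys every triangle.

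There are now two ways for a set of labels to span few edges. One is to use only about $1/p$ values in \emph{each} coordinate. Such a set has density about $p^2$, so a vertex steered into it pays for itself with a lot to spare. The other is to consist mostly of closed pairs, as a neighbourhood does. Such a set may have density $p$, but it can be recognised from a very small sample of its elements. Since the sample has negligible entropy, the vertices of this second kind should have weight $O(p)$. In both cases we recover~\eqref{eq:heuristic}.

\section{The construction}\label{sec:construction}

In this section we define the template and the subgraph $H$, and state our main technical result. Given a sufficiently large real number $k$, set
\begin{equation}\label{eq:parameters}
p=\bigg(\frac{\log k}{k}\bigg)^{1/2},\qquad \ell=\log(1/p),\qquad m=\big\lceil 10^{-4}p^{-2}\big\rceil\qquad\text{and}\qquad \Omega=[m]^2 .
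\end{equation}
We call the elements $a=(a_1,a_2)$ of $\Omega$ \emph{labels}, and note that $|\Omega|+1\le p^{-4}$.

\subsection{Construction of the template}

Let $\Gamma_1$ and $\Gamma_2$ be independent copies of $G(m,p)$ on the vertex set $[m]$. We say that $x,y\in[m]$ are \emph{closed in} $\Gamma_i$ if they are equal or have a common neighbour in $\Gamma_i$. A pair of labels $a,b$ is \emph{closed} if $a_i,b_i$ are closed in $\Gamma_i$ for some $i\in\{1,2\}$, and is \emph{open} otherwise.

We say that $ab$ is an \emph{edge of type} $i$ if
\begin{itemize}
\item $a_ib_i$ is an edge of $\Gamma_i$;
\item $a_i$ and $b_i$ have no common neighbour $z<\min\{a_i,b_i\}$ in $\Gamma_i$; and
\item $a_{3-i}$ and $b_{3-i}$ are not closed in $\Gamma_{3-i}$.
\end{itemize}
The \emph{template} $T$ is the graph on $\Omega$ formed by the edges of both types. This is the deletion rule of~\cite{HHKP}.

\begin{observation}\label{obs:triangle-free}
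The graph $T$ is triangle-free.
\end{observation}

\begin{proof}
In a triangle $abc$, two edges share a type, say $ab$ and $ac$ have type $i$. Then $b_i,c_i$ are closed in $\Gamma_i$, so $bc$ does not have type $3-i$ and must have type $i$. Hence $a_i,b_i,c_i$ form a triangle in $\Gamma_i$. The least of these three vertices is a common neighbour of the other two, which contradicts the second condition.
\end{proof}

\subsection{The subgraph and the main technical result}

Let $G$ be a graph on the vertex set $[n]$, and let $\lambda(1),\ldots,\lambda(n)$ be independent uniformly random labels. We define the spanning subgraph $H$ by
\[ E(H)=\big\{uv\in E(G):\lambda(u)\lambda(v)\in E(T)\big\}. \]
Since $\lambda$ is a homomorphism from $H$ to $T$, the graph $H$ is triangle-free.

\begin{theorem}\label{thm:technical}
For every sufficiently large $k$ there is an outcome of $\Gamma_1,\Gamma_2$ with the following property. For every graph $G$ and weighting $w$ with $\alpha_w(G)\le1/k$, we have
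\[ \EE\,\alpha_w(H)\le 2^{27}p, \]
where the expectation is over the labels.
\end{theorem}

In Section~\ref{sec:template} we establish the two properties of $T$ that we need. In Section~\ref{sec:entropy} we show that a positive proportion of a heaviest independent set consists of vertices whose labels are hard to predict. In Section~\ref{sec:free} we bound the weight of those vertices, and in Section~\ref{sec:final} we combine the two estimates. We have not tried to optimise the constants.

\subsection{Universal notation and a concentration inequality}

We assume throughout that $k$ is sufficiently large. Asymptotic notation refers to $k\to\infty$ and is uniform in $G$ and $w$. Logarithms are natural, and all measures are probability measures. The marginals of a measure $\mu$ on $\Omega$ are denoted by $\mu^1$ and $\mu^2$. We write $\Op(b)$ and $\Cl(b)$ for the sets of labels that form an open pair and a closed pair with $b$, respectively.

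We use the following standard form of Chernoff's inequality several times.

\begin{lemma}\label{lem:chernoff}
Let $\cF_1\subset\cdots\subset\cF_{N+1}$ be a filtration and, for each $u\in[N]$, let $Y_u\in\{0,1\}$ be $\cF_{u+1}$-measurable. Set $Y=\sum_uY_u$ and $Q=\sum_u\EE[Y_u\mid\cF_u]$. Then, for all $t\ge0$,
\[ \PP\big(Y\le Q/2-t\big)\le e^{-t}\qquad\text{and}\qquad \PP\big(Y\ge 3Q/2+t\big)\le e^{-t/2}. \]
\end{lemma}

\begin{proof}
Write $q_u=\EE[Y_u\mid\cF_u]$. Since $1-1/e\ge1/2$ and $\sqrt e-1\le3/4$, we have $\EE[e^{-Y_u}\mid\cF_u]\le e^{-q_u/2}$ and $\EE[e^{Y_u/2}\mid\cF_u]\le e^{3q_u/4}$. Thus $e^{Q/2-Y}$ and $e^{Y/2-3Q/4}$ both have expectation at most one, and the result follows from Markov's inequality.
\end{proof}

\section{Open pairs and edges in the template}\label{sec:template}

For $i\in\{1,2\}$, we say that a measure $\mu$ on $\Omega$ is \emph{$i$-spread} if
\[ \mu^i(x)\le p^{4/3}\qquad\text{and}\qquad \mu^{3-i}(x)\le p^{2/3}\qquad\text{for all }x\in[m]. \]
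Note that an average of $i$-spread measures is $i$-spread. The goal of this section is the following lemma, which contains everything that we will use about $T$ apart from Observation~\ref{obs:triangle-free}.

\begin{lemma}\label{lem:template}
With probability $1-o(1)$, the following hold for each $i\in\{1,2\}$ and all $i$-spread measures $\mu$ and $\nu$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{T:edges} Let $a\sim\mu$ and $b\sim\nu$ be independent. If the pair $a,b$ is open with probability at least $1/16$, then $ab\in E(T)$ with probability at least $p/40$.
\item\label{T:closed} At most $2^{13}p|\Omega|$ labels $b$ satisfy $\mu(\Cl(b))\ge1/16$.
\end{enumerate}
\end{lemma}

We first prove versions of these statements for sets, and then pass to measures by sampling.

\subsection{Open pairs give edges}

For disjoint sets $A,B\subset\Omega$, let $\operatorname{op}(A,B)$ and $e_T(A,B)$ be the numbers of open pairs and of edges of $T$ in $A\times B$. Set $s=\lceil p^{-6/5}\rceil$. The next proof uses the ordered exposure of~\cite{HHHKP}.

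\begin{lemma}\label{lem:open-sets}
With probability $1-o(1)$, the following holds for each $i\in\{1,2\}$. If $A,B\subset\Omega$ are disjoint sets of size at most $s$, and the elements of $A\cup B$ have distinct $i$th coordinates, then
\[ e_T(A,B)\ge\frac p2\cdot\operatorname{op}(A,B)-10s\ell . \]
\end{lemma}

\begin{proof}
Fix $i$, $A$ and $B$, and condition on $\Gamma_{3-i}$. Distinct pairs $(a,b)\in A\times B$ project to distinct pairs $\{a_i,b_i\}$. Call such a projection \emph{available} if $ab$ satisfies the second and third conditions in the definition of an edge of type $i$.

Expose the pairs of $\Gamma_i$ in increasing order of their smaller endpoint. Then whether a pair is available is known before it is exposed. Every open pair in $A\times B$ has an available projection, and every available pair that belongs to $\Gamma_i$ gives an edge of $T$. So we may apply Lemma~\ref{lem:chernoff} with $Y\le e_T(A,B)$ and $Q\ge p\cdot\operatorname{op}(A,B)$, and the claimed inequality fails with probability at most $e^{-10s\ell}=p^{10s}$. There are at most $2(|\Omega|+1)^{2s}\le2p^{-8s}$ choices for $i$, $A$ and $B$.
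\end{proof}

\subsection{Closed pairs come from neighbourhoods}

Set $r=\lceil\ell^2\rceil$, and write $N(S)$ for the union of the neighbourhoods of the vertices in $S$. We need three routine properties of the random graph, whose proof we defer to Appendix~\ref{sec:appendix}.

\begin{lemma}\label{lem:seed}
With probability $1-o(1)$, the graph $\Gamma\sim G(m,p)$ has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{S:degree} The maximum degree is at most $2pm$.
\item\label{S:sparse} Every set $U$ of at most $2r$ vertices spans at most $3|U|$ edges.
\item\label{S:second} For every set $S$ of $r$ vertices, fewer than $r$ vertices outside $S$ have at least $r/1536$ neighbours in $N(S)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:closed-sets}
Let $\Gamma$ have the properties in Lemma~\ref{lem:seed}, and let $S$ be a set of $r$ vertices. Then at most $2^{12}pm$ vertices are closed in $\Gamma$ with at least $r/64$ elements of $S$.
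\end{lemma}

\begin{proof}
Write $d_S(z)=|N(z)\cap S|$ and let $Z=\{z\in[m]:d_S(z)\ge13\}$. Choose $Z'\subset Z$ of size $\min\{|Z|,r\}$. By~\ref{S:sparse},
\[ 13|Z'|\le\sum_{z\in Z'}d_S(z)\le 2e\big(\Gamma[S\cup Z']\big)\le 6\big(r+|Z'|\big). \]
Hence $|Z'|<r$, so $Z'=Z$ and $\sum_{z\in Z}d_S(z)\le12r$.

A vertex $x\notin S$ is closed with at most $\sum_{z\in N(x)}d_S(z)$ elements of $S$. If this sum is at least $r/64$, then
\[ \sum_{z\in N(x)\cap Z}d_S(z)\ge\frac r{128}\qquad\text{or}\qquad 12\,|N(x)\cap N(S)|\ge\frac r{128}. \]
By~\ref{S:degree}, the first sum has total at most $2pm\cdot12r$ over all $x$, so the first alternative holds for at most $3072pm$ vertices. By~\ref{S:second}, the second holds for fewer than $r$. Allowing for $S$ itself, there are at most $3072pm+2r\le2^{12}pm$ vertices in all.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:template}}

\begin{proof}[Proof of Lemma~\ref{lem:template}]
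We may assume that the conclusion of Lemma~\ref{lem:open-sets} holds, and that $\Gamma_1$ and $\Gamma_2$ have the properties in Lemma~\ref{lem:seed}.

For~\ref{T:edges}, take $s$ samples from $\mu$ and $s$ samples from $\nu$, all independent. Discard every sample that shares its $i$th coordinate with another sample, and let $A$ and $B$ be what remains of the two groups. A given sample is discarded with probability at most $2sp^{4/3}=o(1)$, and so $\EE\operatorname{op}(A,B)\ge(1/16-o(1))s^2$. Taking expectations in Lemma~\ref{lem:open-sets} gives
\[ \PP\big(ab\in E(T)\big)\ge\frac{\EE\,e_T(A,B)}{s^2}\ge\bigg(\frac1{32}-o(1)\bigg)p-\frac{10\ell}{s}\ge\frac p{40}. \]

For~\ref{T:closed}, let $j\in\{1,2\}$, and let $X_j$ be the set of $x\in[m]$ that are closed in $\Gamma_j$ with a sample from $\mu^j$ with probability at least $1/32$. Take $r$ independent samples from $\mu^j$. They are distinct with probability at least $1-r^2p^{2/3}$. By Chernoff's inequality, with probability at least $1-me^{-r/256}$, every $x\in X_j$ is closed with at least $r/64$ of them. Both events hold for some outcome, so $|X_j|\le2^{12}pm$ by Lemma~\ref{lem:closed-sets}. Finally, if $\mu(\Cl(b))\ge1/16$, then $b_1\in X_1$ or $b_2\in X_2$.
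\end{proof}

From now on we fix an outcome of $\Gamma_1,\Gamma_2$ for which the conclusion of Lemma~\ref{lem:template} holds.

\section{The information in an independent set}\label{sec:entropy}

Fix a graph $G$ on $[n]$ and a weighting $w$ with $\alpha_w(G)\le1/k$, and number the vertices so that
\[ w(1)\ge w(2)\ge\cdots\ge w(n). \]
Let $I$ be a heaviest independent set of $H$, with ties broken by a fixed rule, so that $I$ is a function of the labels. Set $\rho=\EE\,w(I)$. Theorem~\ref{thm:technical} holds if $\rho<p$, so in this section and the next we assume that
\begin{equation}\label{eq:rho}
\rho\ge p .
\end{equation}

Write $\lambda_{<v}=(\lambda(1),\ldots,\lambda(v-1))$, and let $\mu_v$ be the conditional law of $\lambda(v)$ given $\lambda_{<v}$ and $I\cap[v]$. For a measure $\mu$ on $\Omega$ and $i\in\{1,2\}$, define
\[ L_i(\mu)=\big\{a\in\Omega:\ \mu^i(a_i)\le p^{7/5}\ \text{ and }\ \mu^{3-i}(a_{3-i})\le p^{4/5}\big\}. \]
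Set $\delta=1/40$. We say that a vertex $v$ is \emph{$i$-free} if
\[ v\in I\qquad\text{and}\qquad\mu_v\big(L_i(\mu_v)\big)\ge\delta, \]
and we write $F_i$ for the set of $i$-free vertices. Note that whether $v\in F_i$ is determined by $\lambda_{<v}$ and $I\cap[v]$. The aim of this section is to prove that free vertices carry a positive proportion of the weight.

\begin{lemma}\label{lem:many-free}
We have $\EE\,w(F_1\cup F_2)\ge\rho/10$.
\end{lemma}

\subsection{A weighted chain rule}

Let $\mathrm H$ denote Shannon entropy. For a measure $\mu$ on a finite set $X$, let
\[ D(\mu)=\log|X|-\mathrm H(\mu)=\sum_{x\in X}\mu(x)\log\big(|X|\mu(x)\big)\ge0 \]
be its divergence from the uniform measure. We also set $h(\sigma)=\sigma\log(e/\sigma)$, with $h(0)=0$. This function is increasing and concave on $[0,1]$, and it bounds the entropy of a Bernoulli variable of mean $\sigma$.

The next lemma is the only place where we use the order of the weights.

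\begin{lemma}\label{lem:chain}
Let $A\subset[n]$ be a random set, which may depend arbitrarily on the labels, and let $\pi_v$ be the conditional law of $\lambda(v)$ given $\lambda_{<v}$ and $A\cap[v]$. Then
\[ \sum_{v=1}^n w(v)\,\EE\,D(\pi_v)\le h\big(\EE\,w(A)\big). \]
\end{lemma}

\begin{proof}
Fix $u\in[n]$. Since conditioning does not increase entropy, for each $v\le u$ we have
\[ \EE\,D(\pi_v)\le\log|\Omega|-\mathrm H\big(\lambda(v)\mid\lambda_{<v},\,A\cap[u]\big). \]
Summing over $v\le u$ and using the chain rule, we obtain
\[ \sum_{v\le u}\EE\,D(\pi_v)\le \mathrm H(\lambda_{<u+1})-\mathrm H\big(\lambda_{<u+1}\mid A\cap[u]\big)\le \mathrm H\big(A\cap[u]\big)\le\sum_{v\le u}h\big(\PP(v\in A)\big). \]
Multiply by $w(u)-w(u+1)\ge0$, where $w(n+1)=0$, and sum over $u$. This bounds the left-hand side of the lemma by $\sum_vw(v)h(\PP(v\in A))$, and Jensen's inequality completes the proof.
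\end{proof}

We record a consequence that will be used in Section~\ref{sec:free}. It says that a light set cannot help us to guess many labels.

\begin{corollary}\label{cor:guess}
Let $A\subset[n]$ be a random set. For each $v$, let $Z_v\subset\Omega$ be determined by $\lambda_{<v}$ and $A\cap[v]$, and suppose that $|Z_v|\le\zeta|\Omega|$ always. Then
\[ \sum_{v=1}^n w(v)\,\PP\big(\lambda(v)\in Z_v\big)\le2\zeta+h\big(\EE\,w(A)\big). \]
\end{corollary}

\begin{proof}
Let $\pi$ be a measure on $\Omega$ and let $|Z|\le\zeta|\Omega|$. By Jensen's inequality, summing over the support of $\pi$,
\[ \pi(Z)-D(\pi)=\sum_a\pi(a)\log\frac{e^{\mathbf 1(a\in Z)}}{|\Omega|\pi(a)}\le\log\big(1+(e-1)\zeta\big)\le2\zeta. \]
Since $\PP(\lambda(v)\in Z_v)=\EE\,\pi_v(Z_v)$, the result follows from Lemma~\ref{lem:chain}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:many-free}}

The following observation is where we gain from having two coordinates.

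\begin{observation}\label{obs:deficit}
If $\mu(L_1(\mu))<\delta$ and $\mu(L_2(\mu))<\delta$, then $D(\mu)\ge1.13\,\ell$.
\end{observation}

\begin{proof}
Write $\log^+x=\max\{\log x,0\}$ and set
\[ g(a)=\log^+\big(m\mu^1(a_1)\big)+\log^+\big(m\mu^2(a_2)\big). \]
By the subadditivity of entropy and the inequality $x\log x\ge-1/e$,
\[ D(\mu)\ge D(\mu^1)+D(\mu^2)\ge\sum_a\mu(a)g(a)-2/e. \]
Suppose that $a\notin L_1(\mu)\cup L_2(\mu)$. Then either one of $\mu^1(a_1)$ and $\mu^2(a_2)$ exceeds $p^{4/5}$, or both exceed $p^{7/5}$. Since $\log m=2\ell-O(1)$, in either case $g(a)\ge6\ell/5-O(1)$. These labels have total measure at least $1-2\delta=19/20$, and hence $D(\mu)\ge1.14\,\ell-O(1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:many-free}]
Apply Lemma~\ref{lem:chain} with $A=I$. By Observation~\ref{obs:deficit} and~\eqref{eq:rho},
\[ 1.13\,\ell\cdot\EE\,w\big(I\setminus(F_1\cup F_2)\big)\le h(\rho)\le(\ell+1)\rho. \]
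Thus $\EE\,w(I\setminus(F_1\cup F_2))\le9\rho/10$, as required.
\end{proof}

\section{The weight of the free vertices}\label{sec:free}

Set $d=\lceil2^{15}\ell/p\rceil$. In this section we prove the following counterpart of Lemma~\ref{lem:many-free}.

\begin{lemma}\label{lem:few-free}
For each $i\in\{1,2\}$, we have
\[ \EE\,w(F_i)\le\frac dk+2^{21}p+\frac\rho{40}. \]
\end{lemma}

Fix $i$ and write $F=F_i$. The free vertices with few earlier free neighbours are handled by the hypothesis on $G$. For the others, we choose a very light set of witnesses $W\subset F$, and show that their labels can often be guessed from $W$. Corollary~\ref{cor:guess} then bounds their weight. Throughout this section, neighbours of vertices are taken in $G$.

\subsection{Definition of the witnesses}

For $u\in F$, let $\nu_u$ be the measure $\mu_u$ conditioned on $L_i(\mu_u)$. By the definition of a free vertex, for all $a\in\Omega$ and $x\in[m]$ we have
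\begin{equation}\label{eq:nu}
\delta\nu_u(a)\le\mu_u(a),\qquad \nu_u^i(x)\le40p^{7/5}\qquad\text{and}\qquad\nu_u^{3-i}(x)\le40p^{4/5}.
\end{equation}
In particular, $\nu_u$ is $i$-spread, and it remains so after conditioning on any set of measure at least $1/2$.

Set $\theta=p^{1/2}$, and let $\xi_1,\ldots,\xi_n$ be uniform in $[0,1]$, independent of each other and of the labels. Define the set of \emph{witnesses} by
\[ W=\bigg\{u\in F:\ \xi_u<\frac{\theta\delta\,\nu_u(\lambda(u))}{\mu_u(\lambda(u))}\bigg\}. \]
The fraction here is at most $\theta$, by~\eqref{eq:nu}, and so
\begin{equation}\label{eq:W-light}
\EE\,w(W)\le\theta\rho.
\end{equation}

Let $\cF_u$ be the $\sigma$-algebra generated by $\lambda_{<u}$, $I\cap[u]$ and $\xi_1,\ldots,\xi_{u-1}$. Since the variables $\xi$ are independent of the labels, the conditional law of $\lambda(u)$ given $\cF_u$ is still $\mu_u$. Hence, on the $\cF_u$-measurable event $\{u\in F\}$, every set $E\subset\Omega$ satisfies
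\begin{equation}\label{eq:conditional}
\PP\big(\lambda(u)\in E\mid\cF_u\big)\ge\delta\nu_u(E)\qquad\text{and}\qquad\PP\big(u\in W,\ \lambda(u)\in E\mid\cF_u\big)=\theta\delta\nu_u(E).
\end{equation}

\subsection{The labels of the earlier neighbours}

For a vertex $v$, let $B(v)$ consist of the first $d$ neighbours of $v$ in $F\cap[v-1]$, or of all of them if there are fewer than $d$. Note that the event $\{u\in B(v)\}$ is $\cF_u$-measurable. When $|B(v)|=d$, we define the $i$-spread measure
\[ \bar\nu_v=\frac1d\sum_{u\in B(v)}\nu_u . \]

Set $q=\theta\delta d$ and $j=\lceil q/4\rceil$, and note that $q\ge p^{-1/2}$. Let $\cG_v$ be the event that $|B(v)|=d$ and the following three statements hold.
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item\label{G:many} The set $B(v)$ contains at least $j$ witnesses.
\item\label{G:sample} For every $b\in\Omega$ and $E\in\{\Op(b),\Cl(b)\}$, if at least $j/2$ witnesses in $B(v)$ have labels in $E$, then $\bar\nu_v(E)\ge1/16$.
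\item\label{G:hit} For every $b\in\Omega$ with $\bar\nu_v(N_T(b))\ge p/40$, some $u\in B(v)$ has $\lambda(u)\in N_T(b)$.
\end{enumerate}
The event $\cG_v$ is $\cF_v$-measurable. We stress that in the next lemma we do not condition on $v\in I$.

\begin{lemma}\label{lem:good}
For every vertex $v$, we have $\PP\big(|B(v)|=d\text{ and }\cG_v\text{ fails}\big)\le p^2$.
\end{lemma}

\begin{proof}
Fix $E\subset\Omega$, and apply Lemma~\ref{lem:chernoff} to the number $Y$ of witnesses in $B(v)$ with labels in $E$. By~\eqref{eq:conditional}, we have $Q=q\bar\nu_v(E)$ whenever $|B(v)|=d$.

If~\ref{G:many} fails then, for $E=\Omega$, we have $Y\le Q/2-q/4$. This has probability at most $e^{-q/4}$. If~\ref{G:sample} fails for $E$, then $Y\ge q/8$ and $Q<q/16$, so $Y\ge3Q/2+q/32$. This has probability at most $e^{-q/64}$.

Finally, fix $b\in\Omega$, and apply Lemma~\ref{lem:chernoff} to the number $Y$ of vertices in $B(v)$ with labels in $N_T(b)$. If~\ref{G:hit} fails for $b$, then $Y=0$ and, by~\eqref{eq:conditional}, $Q\ge\delta dp/40\ge20\ell$. This has probability at most $e^{-10\ell}=p^{10}$.

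Since $|\Omega|\le p^{-4}$, the total is at most $e^{-q/4}+2p^{-4}e^{-q/64}+p^6\le p^2$.
\end{proof}

\subsection{Guessing a label from the witnesses}

Suppose that $v$ has at least $j$ neighbours in $W\cap[v-1]$, and let $u_1,\ldots,u_j$ be the first $j$ of them. Define
\[ Z_v'=\big\{b\in\Omega:\ \lambda(u_t)\in\Cl(b)\text{ for at least }j/2\text{ values of }t\in[j]\big\}. \]
If $v$ has fewer than $j$ such neighbours, set $Z_v'=\emptyset$. Now let
\[ Z_v=\begin{cases}Z_v'&\text{if }|Z_v'|\le2^{13}p|\Omega|,\\ \emptyset&\text{otherwise.}\end{cases} \]
The point of this definition is that $Z_v$ can be computed from $\lambda_{<v}$ and $W\cap[v-1]$, with no further knowledge of $I$ or $F$.

\begin{lemma}\label{lem:guess}
If $v\in F$ and $\cG_v$ holds, then $\mu_v(Z_v)\ge\delta/2$.
\end{lemma}

\begin{proof}
Recall that $W\subset F$ and that $B(v)$ is an initial segment of the earlier neighbours of $v$ in $F$. So~\ref{G:many} implies that $u_1,\ldots,u_j$ exist and lie in $B(v)$. By~\ref{G:sample}, every $b\in Z_v'$ satisfies $\bar\nu_v(\Cl(b))\ge1/16$. Lemma~\ref{lem:template}\ref{T:closed} now gives $|Z_v'|\le2^{13}p|\Omega|$, and so $Z_v=Z_v'$. Using~\ref{G:sample} again, we deduce that
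\begin{equation}\label{eq:outside}
\bar\nu_v\big(\Op(b)\big)\ge1/16\qquad\text{for all }b\notin Z_v.
\end{equation}

Suppose that $\mu_v(Z_v)<\delta/2$. Then $\nu_v(Z_v)<1/2$, by~\eqref{eq:nu}, so the measure $\nu$ obtained by conditioning $\nu_v$ on $\Omega\setminus Z_v$ is $i$-spread. By~\eqref{eq:outside}, we may apply Lemma~\ref{lem:template}\ref{T:edges} to $\bar\nu_v$ and $\nu$. It follows that some label $b$ with $\nu(b)>0$ satisfies $\bar\nu_v(N_T(b))\ge p/40$. By~\ref{G:hit}, there is a vertex $u\in B(v)$ with $\lambda(u)\in N_T(b)$.

Now $\mu_v(b)>0$, so there is a labelling with the same values of $\lambda_{<v}$ and $I\cap[v]$ in which $\lambda(v)=b$. In this labelling $uv$ is an edge of $H$, while $u,v\in I$. This contradicts the independence of $I$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:few-free}}

\begin{proof}[Proof of Lemma~\ref{lem:few-free}]
We split $F$ into three parts. The vertices $v\in F$ with $|B(v)|<d$ can be properly coloured in $G$ with $d$ colours, greedily in increasing order. Since $\alpha_w(G)\le1/k$, they have weight at most $d/k$. By Lemma~\ref{lem:good}, the vertices with $|B(v)|=d$ for which $\cG_v$ fails have expected weight at most $p^2$.

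For the remaining vertices, we use Lemma~\ref{lem:guess} and the fact that $Z_v$ is $\cF_v$-measurable to see that
\[ \PP\big(\lambda(v)\in Z_v\big)=\EE\,\mu_v(Z_v)\ge\frac\delta2\cdot\PP\big(v\in F\text{ and }\cG_v\big). \]
Apply Corollary~\ref{cor:guess} with $A=W$ and $\zeta=2^{13}p$. Together with~\eqref{eq:W-light}, this gives
\[ \sum_{v=1}^nw(v)\,\PP\big(v\in F\text{ and }\cG_v\big)\le80\big(2^{14}p+h(\theta\rho)\big). \]
By~\eqref{eq:rho} we have $h(\theta\rho)\le p^{1/2}(1+3\ell/2)\rho=o(\rho)$. Since $p^2+80\cdot2^{14}p\le2^{21}p$, adding the three contributions proves the lemma.
\end{proof}

\section{Bounding the independence number and the proof of Theorem~\ref{thm:main}}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:technical}]
Recall that $\rho=\EE\,\alpha_w(H)$, and that we may assume $\rho\ge p$. By Lemmas~\ref{lem:many-free} and~\ref{lem:few-free},
\[ \frac\rho{10}\le2\bigg(\frac dk+2^{21}p\bigg)+\frac\rho{20}. \]
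Since $\ell\le(\log k)/2$ and $p^2k=\log k$, we have $d/k\le2^{15}p$. Therefore $\rho\le40(2^{15}+2^{21})p\le2^{27}p$.
\end{proof}

Both theorems from the introduction now follow quickly.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:alpha}]
Let $k\ge2$ and suppose that $\alpha_w(G)\le1/k$. We claim that $G$ has a spanning triangle-free subgraph $H$ with
\[ \alpha_w(H)\le C\sqrt{\frac{\log k}{k}}, \]
where $C$ is an absolute constant. For large $k$ this follows from Theorem~\ref{thm:technical} and Observation~\ref{obs:triangle-free}. For bounded $k$ the empty subgraph suffices, provided that $C$ is large enough. Taking $w$ uniform and $k=n/\alpha$ gives Theorem~\ref{thm:alpha}. Taking $w$ with $\alpha_w(G)=1/\chi_f(G)$ gives the first statement of Theorem~\ref{thm:main}, and hence $\varphi(t)=O(t^2\log t)$.

For the lower bound, let $H$ be a triangle-free subgraph of $K_n$, and repeatedly remove a largest independent set. By~\eqref{eq:AKS}, it takes $O(\sqrt{x/\log x})$ steps to reduce the number of vertices from $x$ to at most $x/2$. Summing over dyadic values of $x$, we obtain
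\[ \chi_f(H)\le\chi(H)=O\big(\sqrt{n/\log n}\big). \]
Since $\chi_f(K_n)=n$, it follows that $\varphi(t)=\Omega(t^2\log t)$.
\end{proof}

\appendix

\section{Degrees and small subgraphs of the random graph}\label{sec:appendix}

\begin{proof}[Proof of Lemma~\ref{lem:seed}]
By Chernoff's inequality,~\ref{S:degree} fails with probability at most $me^{-pm/3}=o(1)$. Since $mp^3=O(p)$ and $r=\lceil\ell^2\rceil$, the probability that~\ref{S:sparse} fails is at most
\[ \sum_{u=1}^{2r}m^u\big(u^2p\big)^{3u}\le\sum_{u\ge1}\big(64r^6mp^3\big)^u=o(1). \]

Suppose that~\ref{S:degree} and~\ref{S:sparse} hold but~\ref{S:second} fails. Then there are disjoint $r$-sets $S$ and $X$ such that $|N(S)|\le2pmr$ and every $x\in X$ has at least $r/1536$ neighbours in $N(S)$. By~\ref{S:sparse}, at most $12r$ of these incidences lie inside $S\cup X$. So the number $Y$ of edges between $X$ and $N(S)\setminus(S\cup X)$ satisfies
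\[ Y\ge\frac{r^2}{1536}-12r\ge\frac{r^2}{1600}. \]
Now fix $S$ and $X$, and condition on any outcome of the pairs meeting $S$ for which $|N(S)|\le2pmr$. Then $Y$ is binomial with mean at most $2mp^2r^2\le3\cdot10^{-4}r^2$. By Lemma~\ref{lem:chernoff}, we have $Y\ge r^2/1600$ with probability at most $\exp(-10^{-5}r^2)$. There are at most $m^{2r}\le e^{4r\ell}$ choices for $S$ and $X$, and $\ell=o(r)$, so a union bound completes the proof.
\end{proof}

\end{document}
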